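# Quantum chaos for the three-dimensional Anderson operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the high energy spectrum of the operator $H=-\Delta+\sigma\xi$ that generates the parabolic Anderson model on the three-dimensional torus, where $\xi$ is a space white noise. For every $\sigma>0$ the following holds almost surely. The normalised eigenfunctions of energy $E$ are uniformly $O(E^\epsilon)$, for every $\epsilon>0$. The whole sequence of eigenfunctions satisfies Berry's random wave conjecture and is quantum uniquely ergodic. The eigenvalues have the local statistics of the Gaussian orthogonal ensemble. The proofs rest on a Riccati equation satisfied by the squared modulus of the Green function as the noise is switched on.

**Contents**

1. The Anderson operator at high energy
2. A toolkit for the resolvent flow
3. Local law
4. Multilinear functions of eigenfunctions
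5. Eigenfunctions and eigenvalues of $H$

A. The free resolvent

B. High frequencies

## 1 – The Anderson operator at high energy

A singular stochastic partial differential equation raises two questions.

**(a)** What does the equation mean, given that some of its products are not defined?

**(b)** Once it has a meaning, what does the noise do to its solutions?

The high order paracontrolled calculus of Bailleul and Bernicot [BB] answers the analytic part of (a) for the three-dimensional parabolic Anderson model $\partial_tu=\Delta u-\sigma\xi u$. This article is about (b). Since the equation is linear, this is a question about the eigenvalues and eigenfunctions of the renormalised operator
$$H=-\Delta+\sigma\xi .$$

### 1.1 Overview

The operator $H$ was constructed by Allez and Chouk [AC] in dimension 2, and by Labbé [La] and Gubinelli, Ugurcan and Zachhuber [GUZ] in dimension 3. The results available at high energy compare it with the Laplacian. They include Weyl laws [Mo, MvZ] and, on surfaces, heat kernel estimates [BDM] and polynomial $L^q$ bounds on eigenfunctions [MZ].

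In dimension 3, the fine structure of the spectrum should have little to do with that of the Laplacian. A wave of frequency $N$ travels at speed of order $N$ and is scattered at a rate of order $\sigma^2N$. Its mean free path is thus comparable to the size of the torus at all energies, and about $N^2$ Fourier modes get mixed. Physicists expect such a system to behave like a large random matrix [Ef]. It should then have the properties conjectured for the Laplacian of a chaotic geodesic flow:

- random matrix eigenvalue statistics (Bohigas, Giannoni and Schmit [BGS]);
- locally Gaussian eigenfunctions (Berry [Be], in the formulation of [ABM, In]);
- equidistribution of all eigenfunctions (Rudnick and Sarnak [RS]);
- subpolynomial uniform norms (Iwaniec and Sarnak [IS], for arithmetic surfaces).

We prove these four properties for almost every realisation of $H$.

Equidistribution is known for Hecke eigenfunctions [Li] and for some non-local random perturbations of Laplacians [CG]. Gaussian behaviour is known for special toral eigenfunctions [Bo], for randomly propagated Lagrangian states [IV], and on random regular graphs [BS]. For random Schrödinger operators at weak coupling, the works [ESY, BDH] control the dynamics some way beyond the scattering time. A recent preprint [OA] announces absolutely continuous spectrum for the lattice model in infinite volume. We are not aware of an earlier example of a fixed Schrödinger operator on a compact manifold for which random matrix statistics, or Berry's conjecture for all eigenfunctions, has been proved.

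Random matrix theory [EY] does not apply directly. On the $N^2$ relevant modes, the noise is a matrix with $N^4$ entries built from only $N^3$ random variables, so it has no component in the Gaussian orthogonal ensemble (GOE). We proceed in three steps.

**1. Local law.** *The Green function is controlled almost down to the spacing of the eigenvalues.*

**2. Products of eigenfunctions.** *Integrals of products of eigenfunctions with nearby energies obey Wick's rule.*

**3. A hidden GOE.** *By Wick's rule for four eigenfunctions, a small independent piece of the noise acts on nearby eigenfunctions as a GOE matrix. Known results on Dyson Brownian motion then apply.*

### 1.2 The mechanics of the resolvent flow

Ignore renormalisation in this paragraph. Let $b_t$ be a Brownian motion with values in white noises, let $z_t$ be a spectral parameter moving with constant velocity $-m$, and put $G=(-\Delta+b_t-z_t)^{-1}$. Itô's formula gives
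$$dG=-G\,db\,G+G\,\delta\,G\,dt,\qquad \delta(x)=G(x,x)-m .$$
Regard the kernels $T(x,y)=|G(x,y)|^2$ and $U(x,y)=G(x,y)^2$ as operators. Up to martingales and terms containing $\delta$, they solve
$$\dot T=T^2,\qquad \dot U=U^2 .$$
The operator $T$ acts on constants essentially as multiplication by $\omega=\operatorname{Im}m/\operatorname{Im}z$. This number solves $\dot\omega=\omega^2$ and blows up when $z$ reaches the real axis. On the torus, the rest of $T$ and the whole of $U$ start with strictly smaller norm, so they do not blow up.

Three estimates then support each other.

- If $T$ is close to rank one, the $L^4$ norms of the rows of $G$ grow no faster than for a GOE matrix.
- These $L^4$ norms control the martingale parts of $T$ and $U$ in operator norm.
- They also control the martingale part of $\delta$, whose drift $U\delta$ is harmless if $U$ is small compared with $\omega$.

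Stochastic characteristics for resolvents are taken from von Soosten and Warzel [vSW]. Flows of $|G|^2$ were used for random band matrices by Dubova and Yang [DY] and by Yau and Yin [YY]. Matrix concentration was applied to the Anderson model by Black, Drogin and Hernández [BDH]. Step 2 is in the spirit of the eigenvector moment flow [BY] and of eigenstate thermalisation for Wigner matrices [CES]. Step 3 follows the strategy described in [EY], once the GOE component has been found.

### 1.3 Setting and results

Let $\mathbb T=(\mathbb R/\mathbb Z)^3$, and write $e_q(x)=e^{iq\cdot x}$ for $q\in2\pi\mathbb Z^3$. Fix $\sigma>0$ and a smooth, radial, compactly supported function $\chi$ equal to 1 near 0. Multiplying the Fourier coefficients of $\xi$ by $\chi(\varepsilon q)$ defines $\xi_\varepsilon$. Put
$$H_\varepsilon=-\Delta+\sigma\xi_\varepsilon+c_\varepsilon .$$

We use the construction of $H$ in the following form [La, GUZ]. There are constants
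$$c_\varepsilon=\sigma^2\sum_{q\ne0}\chi(\varepsilon q)^2|q|^{-2}+O(|\log\varepsilon|),$$
an exponent $\theta>0$, and a random self-adjoint operator $H$ with compact resolvent and continuous eigenfunctions, with the following property. Almost surely there is $\mathfrak a$ such that, along $\varepsilon=2^{-j}$, one has $H_\varepsilon+\mathfrak a\ge1$ and
$$\big\|(H+\mathfrak a)^{-1}-(H_\varepsilon+\mathfrak a)^{-1}\big\|_{L^2\to L^2}=O(\varepsilon^\theta).\tag{1.1}$$
The rate combines the locally Lipschitz dependence of the resolvent on the enhanced noise with the stochastic estimates for the latter; see also [HL2, CC].

Let $E_1\le E_2\le\cdots$ be the eigenvalues of $H$, and let $(\phi_n)$ be any real orthonormal basis of corresponding eigenfunctions.

**Theorem 1 (Delocalisation).** *Almost surely, for every $0<\epsilon<1$,*
$$\|\phi_n\|_\infty=O(E_n^{\epsilon}),\qquad \#\big\{n:\ E\le E_n\le E+E^{\epsilon-1/2}\big\}=\big(1+o(1)\big)\frac{E^\epsilon}{4\pi^2},$$
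*as $n$ and $E$ tend to infinity.*

Berry's random wave is the centred Gaussian field $\Psi$ on $\mathbb R^3$ with covariance $\operatorname{sinc}|y-y'|$, where $\operatorname{sinc}r=\sin r/r$.

**Theorem 2 (Random waves).** *Almost surely, for every continuous function $\vartheta$ on $\mathbb T$, every $p\ge1$ and all $y_1,\dots,y_p\in\mathbb R^3$,*
$$\int_{\mathbb T}\vartheta(x)\prod_{i=1}^p\phi_n\Big(x+\frac{y_i}{\sqrt{E_n}}\Big)dx\ \longrightarrow\ \Big(\int_{\mathbb T}\vartheta\Big)\,\mathbb E\prod_{i=1}^p\Psi(y_i).\tag{1.2}$$
*If $x$ is uniform in a non-empty open subset of $\mathbb T$, the function $\phi_n(x+\cdot/\sqrt{E_n})$ converges in law to $\Psi$, for the topology of locally uniform convergence.*

No subsequence is discarded in this statement. For a symbol $\mathsf a\in C_c^\infty(\mathbb T\times\mathbb R^3)$, set $\mathrm{Op}_n(\mathsf a)e_q=\mathsf a(\cdot,q/\sqrt{E_n})\,e_q$.

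**Corollary 3 (Quantum unique ergodicity).** *Almost surely, for every such symbol, $\langle\phi_n,\mathrm{Op}_n(\mathsf a)\phi_n\rangle$ converges to the average of $\mathsf a$ over $\mathbb T\times S^2$.*

Denote by $\mathrm{Sine}_1$ the bulk limit of the GOE eigenvalue process, with unit intensity. The spectrum seen from the energy $E$ is the configuration
$$\Xi_E=\Big\{\frac{\sqrt E}{4\pi^2}(E_n-E)\Big\}_{n\ge1}.$$

**Theorem 4 (GOE statistics).** *The point process $\Xi_E$ converges in law to $\mathrm{Sine}_1$ as $E\to\infty$. Moreover, for almost every fixed realisation of $\xi$, if $E$ is uniform in $[0,\bar E]$, then $\Xi_E$ converges in law to $\mathrm{Sine}_1$ as $\bar E\to\infty$.*

We only treat the flat torus, and not the general closed manifolds of [BB].

Section 2 collects the tools. Steps 1 and 2 are carried out in Sections 3 and 4. Section 5 contains Step 3 and the proofs of the above statements. Two technical results of Section 2 are proved in the appendices.

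## 2 – A toolkit for the resolvent flow

Throughout, $N$ is a large integer. An event holds *with high probability* if its complement has probability $O(N^{-D})$ for every $D$. We write $A\prec B$ if, for every $\epsilon>0$, one has $|A|\le N^\epsilon B$ with high probability. Such bounds survive polynomially many unions. For trigonometric polynomials of polynomial degree, they therefore pass from single points to suprema.

For an operator $A$, we write $\|A\|$ for its norm on $L^2$, and $\|A\|_*$ for the larger of its norms on $L^1$ and $L^\infty$. The latter dominates the norm on every $L^p$. The transpose, without conjugation, is $A^{\mathsf t}$.

### 2.1 Splitting the noise

Set
$$a=\tfrac1{100},\qquad c_0=\tfrac a3,\qquad \Lambda=N^{1+a},\qquad \beta=N^{-1/4}.$$
Take a dyadic number $\varepsilon=\varepsilon(N)\asymp N^{-A_0}$, with $A_0\ge2$ so large that (1.1) is $O(N^{-100})$. Let $Q_L$ be the Fourier projection on $\{|q|_\infty\le L\}$. Its kernel has $L^1$ norm $O(\log^3L)$. Put
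$$P=Q_{4N},\qquad P^\perp=1-P,\qquad Q=Q_\Lambda .$$

Let $V=\sigma(1-Q)\xi_\varepsilon$ and $c_V=\mathbb E|\nabla\Delta^{-1}V|^2$. Realise $\sigma Q\xi$ as $Qb_{\sigma^2}$, where $b$ is a cylindrical Brownian motion on $L^2(\mathbb T)$ independent of $V$. Fix $t_*\in[\sigma^2/2,\sigma^2]$ and define
$$K_t=-\Delta+V+c_V+V_0+Qb_t,\qquad 0\le t\le t_* .$$
Here $V_0$ is a real potential, independent of $V$ and $(b_t)_{t\le t_*}$, with $\|V_0\|_\infty\prec N^{2/3}$. It is zero except in Section 5.2. When $V_0=0$,
$$H_\varepsilon=K_{\sigma^2}+c',\qquad c'=c_\varepsilon-c_V=O(\Lambda).$$

Write $R_z=(-\Delta-z)^{-1}$ and
$$G=(K_t-z)^{-1},\quad \mathsf G=PGP,\quad G^\perp=\big(P^\perp(K_t-z)P^\perp\big)^{-1},\quad F=-G^\perp K_tP .$$
Inverses of compressed operators are taken on the range of the projection. The Schur complement formula reads
$$G=(P+F)\,\mathsf G\,(P+F)^{\mathsf t}+G^\perp .\tag{2.1}$$
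The singular nature of $H$ is dealt with in the next statement, proved in Appendix B.

**Proposition 5.** *With high probability, the following holds for all $t\le t_*$ and $|z|\le4N^2$.*

*(i) The operator $B=(K_t+N^2)^{-1}$ is positive, $\|B\|_{HS}\le1$, and $N^2\|B-R_{-N^2}\|_*\le N^{-1/3}$. The same is true with $K_t+c'$ in place of $K_t$.*

*(ii) The operator $G^\perp$ exists, and $\|F\|_*+N^2\|G^\perp-P^\perp R_z\|_*\le\beta$.*

*(iii) If $t=0$ and $\operatorname{Im}z>0$, then $\|\mathsf G^{-1}-P(-\Delta-z)\|\le N^{1-c_0}$.*

All processes are tacitly stopped if one of these bounds fails.

### 2.2 The self-energy

Set
$$\mathcal S_L[A]=\sum_{|q|_\infty\le L}e_qAe_{-q},\qquad \Sigma_L(z)=\sum_{4N<|q|_\infty\le L}\frac1{|q|^2-z}.$$
Thus $\mathcal S_L[A]=\mathbb E[(Q_L\xi)A(Q_L\xi)]$ for a deterministic operator $A$. Write $\operatorname{diag}\mathsf G$ for multiplication by $\mathsf G(x,x)$.

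**Lemma 6.** *Let $20N\le L\le\Lambda$, and assume $\sup|\mathsf G(x,y)|\prec N$. Then $\|\mathcal S_L[G]\|\prec N^{1+3a}$, and*
$$\big\|P\big(\mathcal S_L[G]-\operatorname{diag}\mathsf G-\Sigma_L(z)\big)P\big\|\prec N^2/L+N^{3/4+3a}.$$

**Proof –** The map $\mathcal S_L$ multiplies kernels by the kernel of $Q_L$. So we have both $\|\mathcal S_L[A]\|\lesssim\log^3N\,\sup|A(x,y)|$ and $\|\mathcal S_L[A]\|\lesssim L^3\|A\|$. By (2.1) and Proposition 5, these bounds give the first claim. They also allow us to replace $G$ by $\mathsf G+P^\perp R_z$, with an error $\prec N^{3/4+3a}$.

Frequencies $|q|_\infty>8N$ do not contribute to $P\mathcal S_L[\mathsf G]P$. We may therefore sum over all $q$, which gives $P(\operatorname{diag}\mathsf G)P$.

Last, $\mathcal S_L[P^\perp R_z]$ is the Fourier multiplier $q'\mapsto\sum_{|q|_\infty\le L}f(q'-q)$, where $f$ is the symbol of $P^\perp R_z$. Write $f=f_1+f_2$, with $f_1$ supported in $\{|q|_\infty\le L/2\}$ and $f_2$ smooth and even, with $|\nabla^2f_2|\lesssim L^{-4}$. For $|q'|_\infty\le4N$, the contribution of $f_1$ does not depend on $q'$. That of $f_2$ is even in $q'$, so it differs from its value at 0 by $O(N^2/L)$. ▷

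### 2.3 Characteristics

Fix $E\in[N^2/4,2N^2]$ and $0<\eta\le N$. Set
$$m=\sum_{|q|_\infty\le\Lambda}\frac1{|q|^2-E-iN},\qquad z_t=E+i\eta+(t_*-t)\,m,$$
and
$$\eta_t=\operatorname{Im}z_t,\qquad k_t=N\eta_t,\qquad \omega_t=\frac{\operatorname{Im}m}{\eta_t}.$$
Then $\dot\omega=\omega^2$. Up to a constant, $k_t$ is the expected number of eigenvalues in a window of width $\eta_t$. Let $M$ denote both the operator $PR_{z_0}$ and its convolution kernel. The next lemma is proved in Appendix A.

**Lemma 7.** *(i) One has $|m|\lesssim\Lambda$ and $\operatorname{Im}m=\sqrt E/4\pi+O(1)$. Hence $\omega_0\asymp1$ and $\omega_t\asymp N^2/k_t$. Moreover, for $t\le t_*$ and bounded $y$,*
$$M(0)+\Sigma_\Lambda(z_t)=m+O(N^a),\qquad \operatorname{Im}M(y/\sqrt E)=\operatorname{Im}m\,\operatorname{sinc}|y|+O(N^a).$$

*(ii) One has $\|M\|_\infty\prec N$, $\|M\|_4^2\prec N^{3/4}$ and $\|M\|_2^2=\omega_0+o(1)$.*

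*(iii) There is a constant $c_1>0$ such that all Fourier coefficients of the function $M(x)^2$, and those of $|M(x)|^2$ at non-zero frequencies, have modulus at most $(1-2c_1)\omega_0$.*

### 2.4 Martingale estimates

We use two standard inequalities.

The first is the matrix Freedman inequality [Tr, BGM]. Let $\mathcal M=\sum_j\int A_j\,dB_j$ be an $n\times n$ matrix martingale driven by independent Brownian motions. Let $\mathcal V$ be the larger of the norms of $\int\sum_jA_jA_j^*\,dt$ and $\int\sum_jA_j^*A_j\,dt$. Then
$$\mathbb P\big(\sup_t\|\mathcal M_t\|>r,\ \mathcal V\le v\big)\le2n\,e^{-r^2/2v}.\tag{2.2}$$

The second concerns a continuous Itô process $Y$ with values in a Hilbert space. Suppose its drift has norm at most $\lambda\|Y\|+\alpha_1$, and its quadratic variation grows at rate at most $\lambda\|Y\|^2+\alpha_2$. Here $\lambda,\alpha_1,\alpha_2$ are deterministic, with $\int\lambda\,dt\lesssim1$. The Burkholder–Davis–Gundy and Gronwall inequalities give
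$$\sup_{t'\le t}\|Y_{t'}\|\prec\|Y_0\|+\int_0^t\alpha_1+\Big(\int_0^t\alpha_2\Big)^{1/2}.\tag{2.3}$$

## 3 – Local law

From now on, $G$, $\mathsf G$ and $F$ are evaluated at $(t,z_t)$. The kernel of $\mathsf G$ is symmetric. Define
$$T(x,y)=|\mathsf G(x,y)|^2,\qquad U(x,y)=\mathsf G(x,y)^2,\qquad \delta(x)=\mathsf G(x,x)-M(0).$$
Let $J$ be the orthogonal projection on constants, and put $\tau=T-\omega J$. We also set
$$v_x=\mathsf G(\cdot,x),\qquad u_x=v_x+Fv_x,\qquad T_x=T(\cdot,x).$$
By (2.1), $u_x$ is the kernel $(GP)(\cdot,x)$.

**Theorem 8 (Local law).** *Fix $0<\kappa\le c_0/2$. Uniformly in $E$, $\eta$ and the times $t\le t_*$ for which $k_t\ge N^{4\kappa}$,*
$$\sup_{x,y}|\mathsf G(x,y)-M(x-y)|\prec N^{1-2\kappa},\qquad \|\tau\|+\|U\|\prec1+N^{-\kappa}\omega_t .$$

**Proof –** We only consider times with $k_t\ge N^{4\kappa}$. Thus $\omega_t\lesssim N^{2-4\kappa}$ and $\int\omega\,dt\lesssim\log N$.

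**Step 1. Initial values.** At $t=0$, Proposition 5(iii) and the resolvent identity give $\mathsf G-M=-M\mathcal R_0\mathsf G$, with $\|\mathcal R_0\|\le N^{1-c_0}$. Since $\|M\|\lesssim1/N$, the columns of $\mathsf G-M$ are $O(N^{-c_0})$ in $L^2$, and its entries are $O(N^{1-c_0})$. By Lemma 7, at $t=0$,
$$\|T_x\|_2\prec N^{1-2\kappa},\qquad \max(\|\tau\|,\|U\|)\le(1-c_1)\omega_0 .$$

Let $\bar\nu$ solve $\dot{\bar\nu}=\bar\nu^2$ with $\bar\nu_0=(1-c_1)\omega_0$. Then $1/\bar\nu-1/\omega$ is a positive constant of order 1, so $\bar\nu\lesssim1$. Set $\nu=\bar\nu+N^{-\kappa/2}\omega$, which satisfies $\int\nu\,dt\lesssim1$. We stop all processes as soon as one of the inequalities
$$\sup|\mathsf G-M|<N^{1-\kappa},\qquad \max(\|\tau\|,\|U\|)<\nu\tag{3.1}$$
fails. We shall obtain strictly better bounds for the stopped processes.

**Step 2. Equations.** Itô's formula gives
$$dG=-G\,(Q\,db)\,G+G\big(\mathcal S_\Lambda[G]-m\big)G\,dt .$$
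With (2.1) and Lemmas 6 and 7, this yields
$$d\mathsf G(x,y)=-\int Q(u_xu_y)\,db+\big(\mathsf G(\delta+\mathcal R)\mathsf G\big)(x,y)\,dt,\qquad \|\mathcal R\|\le N^{1-c_0}.\tag{3.2}$$
The Ward identity $GG^*=G^*G=\operatorname{Im}G/\eta_t$ and (3.1) give
$$\|v_x\|_2^2=\omega\big(1+O(N^{-\kappa})\big),\qquad \|\mathsf G\|\lesssim\omega/N,\qquad \mathsf G\mathsf G^*\le\operatorname{Im}\mathsf G/\eta_t .\tag{3.3}$$
In particular $\|T\|_*+\|U\|_*\lesssim\omega$ and $\|\mathsf G\|_{L^2\to L^\infty}\lesssim\sqrt\omega$. By Hölder's inequality,
$$\|\mathsf G\|_{L^2\to L^4}\lesssim\omega^{3/4}N^{-1/2}.\tag{3.4}$$

To compare $u$ with $v$, introduce the kernel
$$\Gamma(w,x)=|v_x(w)|^2+\beta^{-2}|Fv_x(w)|^2 .$$
Since $\|F\|_*\le\beta$ and $Fv_x(w)=\int F(w,w')\,v_{w'}(x)\,dw'$, we have
$$\|\Gamma\|_*\lesssim\omega,\qquad \|\Gamma(\cdot,x)\|_2\lesssim\|T_x\|_2,\qquad \|\Gamma(w,\cdot)\|_2\lesssim\sup_x\|T_x\|_2 .$$
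Moreover $Q(v_xv_y)=v_xv_y$, and $|u_xu_y-v_xv_y|^2\lesssim\beta^2\,\Gamma(\cdot,x)\Gamma(\cdot,y)$. The brackets coming from (3.2) therefore satisfy
$$\Big|\int|Q(u_xu_y)|^2-T^2(x,y)\Big|+\Big|\int\big(Q(u_xu_y)\big)^2-U^2(x,y)\Big|\lesssim\beta\,(\Gamma^{\mathsf t}\Gamma)(x,y),\tag{3.5}$$
where $T^2$ and $U^2$ are operator squares. It follows that
$$dT=(T^2+\mathcal E)\,dt+d\mathcal M,\qquad d\mathcal M(x,y)=-2\operatorname{Re}\Big[\overline{\mathsf G(x,y)}\int Q(u_xu_y)\,db\Big],\tag{3.6}$$
with
$$|\mathcal E(x,y)|\lesssim\beta\,(\Gamma^{\mathsf t}\Gamma)(x,y)+|v_x(y)|\,\big|\big(\mathsf G(\delta+\mathcal R)v_x\big)(y)\big| .$$
From (3.3) and (3.4),
$$\|\mathcal E\|_*\lesssim N^{-\kappa}\omega^2,\qquad \|\mathcal E(\cdot,x)\|_2\lesssim\beta\omega\|T_x\|_2+N^{1/2-\kappa}\omega^{5/4}\|T_x\|_2^{1/2}.\tag{3.7}$$
The kernel $U$ satisfies the analogue of (3.6), with the same bounds.

**Step 3. The rows of $T$.** Apply (2.3) to the $L^2$-valued process $T_x$. Writing $T=\tau+\omega J$, we have
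$$\|TT_x\|_2\le\nu\|T_x\|_2+C\omega^2 .$$
By Young's inequality, the last term of (3.7) is at most
$$\frac{\omega}{\log N}\|T_x\|_2+N^{1-2\kappa}\omega^{3/2}\log N .$$
By (3.5), the quadratic variation of $T_x$ grows at rate at most
$$4\langle T_x,TT_x\rangle+C\beta\omega\|T_x\|_2^2\lesssim\nu\|T_x\|_2^2+\omega^3 .$$
So (2.3) applies with $\lambda=C(\nu+\omega/\log N)$. Using it each time $\omega$ doubles, we obtain, uniformly in $t$,
$$\sup_x\|T_x\|_2\prec\omega+N^{1-2\kappa}\sqrt\omega\lesssim N^{1-2\kappa}\sqrt\omega .\tag{3.8}$$

**Step 4. The norms of $\tau$ and $U$.** The martingale $\mathcal M$ has frequencies $O(N)$, so it is a matrix of size $O(N^3)$. Let $D_w$ be multiplication by $x\mapsto u_x(w)$, and set $A_w=D_w\mathsf G^*D_w$. Then $d\mathcal M$ is $-2$ times the entrywise real part of $\int A_w\,(Q\,db)(w)\,dw$.

By (3.3) and (3.8),
$$\|\mathsf G^*D_w\|^2\le\frac1{\eta_t}\big\|D_w^*(\operatorname{Im}\mathsf G)D_w\big\|_{HS}\lesssim\frac1{\eta_t}\,\|T\|^{1/2}\,\|\Gamma(w,\cdot)\|_2\prec N^{-2\kappa}\omega^2 .$$
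Since $\int|D_w|^2dw\lesssim\omega$, it follows that
$$\Big\|\int A_wA_w^*\,dw\Big\|\prec N^{-2\kappa}\omega^3 .$$
The same holds for $A_w^*A_w$, as $A_w$ is symmetric. The projection $Q$ can only decrease these variances. So (2.2) gives $\|\mathcal M_t\|\prec N^{-\kappa}\omega_t$.

By (3.3), $\|\tau J\|\lesssim N^{-\kappa}\omega$. Hence $T^2-\omega^2J=\tau^2+O(N^{-\kappa}\omega^2)$, and (3.6) implies
$$\|\tau_t\|\le\bar\nu_0+\int_0^t\|\tau\|^2+r\,\omega_t,\qquad r\prec N^{-\kappa}.$$
Subtract the equation for $\bar\nu$, and recall that $\int(\|\tau\|+\bar\nu)\,dt\lesssim1$. Gronwall's lemma gives
$$\|\tau_t\|\le\bar\nu_t+Cr\,\omega_t .\tag{3.9}$$
The same argument gives (3.9) for $U$.

**Step 5. The entries of $\mathsf G$.** By (3.8), the martingale in (3.2) has quadratic variation
$$\lesssim\int\sup_x\|T_x\|_2^2\,dt\prec N^{2-4\kappa}.$$
So it is $\prec N^{1-2\kappa}$. The term with $\mathcal R$ contributes at most $CN^{1-c_0}\int\omega\,dt\prec N^{1-2\kappa}$.

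On the diagonal, the remaining drift is $U\delta$. For fixed $p\in[2,\infty)$, interpolation gives
$$\int\|U\|_{L^p\to L^p}\,dt\lesssim\int\big(\omega^{-1}+N^{-\kappa/2}\big)^{2/p}\,\omega\,dt\lesssim1 .$$
So $\|\delta\|_p\prec N^{1-2\kappa}$, by Gronwall's lemma. Bernstein's inequality $\|\delta\|_\infty\lesssim N^{3/p}\|\delta\|_p$, with $p$ arbitrarily large, yields $\|\delta\|_\infty\prec N^{1-2\kappa}$.

For general $x,y$, the drift $(\mathsf G\delta\mathsf G)(x,y)$ is at most $C\omega\|\delta\|_\infty$. We conclude that $\sup|\mathsf G-M|\prec N^{1-2\kappa}$.

This bound and (3.9) improve on (3.1). With high probability the processes are thus never stopped, and the theorem follows. ▷

We note a representation that is used repeatedly. Let $f$ lie in the spectral subspace of $K_{t_*}$ for $[E-\eta,E+\eta]$, with $\|f\|_2\le1$. By (2.1), at time $t_*$,
$$Pf=\mathsf G\,(P+F)^{\mathsf t}(K_{t_*}-z_{t_*})f=\int\frac{v_x}{\sqrt\omega}\,c(x)\,dx,\qquad \|c\|_2\lesssim\sqrt{N\eta}.\tag{3.10}$$
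When $N\eta$ is a small power of $N$, (3.3) then gives $\|Pf\|_\infty\lesssim\sqrt{N\eta}$.

**Corollary 9.** *The normalised eigenfunctions $\psi$ of $K_{t_*}$ with eigenvalues in $[N^2/3,7N^2/4]$ satisfy*
$$\|\psi\|_\infty\prec1,\qquad \|\psi-P\psi\|_\infty\prec\beta .$$
*For every $\epsilon>0$, with high probability, each interval $[E,E+l]$ in that range with $N^{\epsilon-1}\le l\le N$ contains $(1+o(1))\,l\sqrt E/4\pi^2$ eigenvalues.*

**Proof –** Take $N\eta$ to be an arbitrarily small power of $N$, and let $E$ run over a polynomially fine grid. An eigenfunction with eigenvalue $\lambda$, $|\lambda|\le4N^2$, satisfies $\psi=P\psi+FP\psi$, with $F$ evaluated at $z=\lambda$. The first claim follows from (3.10).

By Theorem 8,
$$\sum_j\|P\psi_j\|_2^2\,\frac{\eta}{(\lambda_j-E)^2+\eta^2}=\int\operatorname{Im}\mathsf G(x,x)\,dx=\big(1+o(1)\big)\frac{\sqrt E}{4\pi}.$$
The weights are $1+O(\beta^2)$ when $|\lambda_j|\le4N^2$. The other terms contribute $O(\eta/N)$, since $P$ has rank $O(N^3)$. Integrating in $E$ over an interval much longer than $\eta$ gives the second claim. ▷

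## 4 – Multilinear functions of eigenfunctions

Fix $p\ge1$, a bounded function $\vartheta$, and $y_1,\dots,y_p\in\mathbb R^3$. The defect in Wick's rule is the $p$-linear form
$$\Phi(f_1,\dots,f_p)=\int\vartheta(x)\prod_if_i\Big(x+\frac{y_i}{\sqrt E}\Big)dx-\Big(\int\vartheta\Big)\sum_\pi\prod_{\{i,j\}\in\pi}\Big(\operatorname{sinc}|y_i-y_j|\int f_if_j\Big),$$
where $\pi$ runs over the pairings of $\{1,\dots,p\}$. It is given by a measure on $\mathbb T^p$ of bounded total variation. For each $i$, it satisfies
$$|\Phi(f_1,\dots,f_p)|\lesssim\|f_i\|_2\prod_{j\ne i}\|f_j\|_{2p}.\tag{4.1}$$

**Theorem 10.** *There is $\gamma_p>0$ with the following property. Put $\bar k=N^{\gamma_p}$ and $k=N^\gamma$, with $0<\gamma\le\gamma_p$ fixed. Then*
$$|\Phi(Pf_1,\dots,Pf_p)|\prec k^{p/2}\,(k/\bar k)^{1/16},$$
*uniformly in $f_1,\dots,f_p$ in the unit ball of the spectral subspace of $K_{t_*}$ for $[E-k/N,E+k/N]$.*

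For $\gamma$ small, the right hand side is a negative power of $N$.

**Proof –** Take $\eta=k/N$. We follow the flow from $k_t=\bar k$ to $k_t=k$ in the logarithmic time $s=\log(\bar k/k_t)$, for which $ds=\omega\,dt$. Put
$$g_x=v_x/\sqrt\omega,\qquad \Pi=\operatorname{Im}\mathsf G/\operatorname{Im}m,\qquad \tilde\delta=\delta/\sqrt\omega,$$
and
$$\mathcal D=\sup\big|\Phi(g^\#_{x_1},\dots,g^\#_{x_p})\big| .$$
Each $g^\#$ stands for $g$ or $\bar g$, and the supremum is over these choices and all points. By (3.10), it is enough to prove that $\mathcal D_s\prec e^{-s/16}$.

**Step 1. Equations.** Applying Theorem 8 with finitely many values of $\kappa$ gives $|\mathsf G-M|\prec N/\sqrt{k_t}\asymp\sqrt\omega$. Lemma 7 gives $\|M\|_{r}\prec N^{1-2/r}$ for $r\ge2$. So, for $\gamma_p$ small,
$$\|g_x\|_{4p}\prec1,\qquad \|\tilde\delta\|_\infty\prec1,\qquad \frac{\|\tau\|+\|U\|}\omega\prec k_t^{-1/4}.\tag{4.2}$$
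In particular $\mathcal D\prec1$.

Let $\tilde b$ be the time-changed cylindrical Brownian motion. Equation (3.2) and the Ward identity read
$$dg_x=-\tfrac12\,g_x\,ds+\int g_w\,g_x(w)\,\big(\tilde\delta(w)\,ds-d\tilde b(w)\big)\,dw,\tag{4.3}$$
$$d\Pi=\frac{\sqrt\omega}{\operatorname{Im}m}\operatorname{Im}\int g_w\otimes g_w\,\big(\tilde\delta(w)\,ds-d\tilde b(w)\big)\,dw,\qquad \Pi=\int g_w\otimes\bar g_w\,dw .\tag{4.4}$$
The prefactor in (4.4) is of order $k_t^{-1/2}$.

These identities hold up to errors in their kernels that are uniformly $\prec N^{-c_0}\bar k$. Since $\Phi$ is a bounded measure and $|g_x|\prec\bar k^{1/2}$, such errors change each expression below by $O(N^{-c_0}\bar k^{C_p})$. We choose $\gamma_p$ so small that this is at most $\bar k^{-4}$. We omit these errors until (4.5).

**Step 2. Diagrams.** A *diagram* is a partition of the $p$ slots of $\Phi$ into singletons and pairs, each block being declared active or passive. We fill the slots as follows.

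- An active singleton receives $g_x^\#$, where $x$ is a fixed point.
- An active pair receives $g^\#_x\otimes g^\#_x$, where $x$ is a variable attached to that pair.
- A passive singleton receives $g_x$, where $x$ is a variable attached to that singleton.
- A passive pair receives the kernel $\Pi$.

This gives a function $h$ of the variables. Let $Y$ be its squared $L^2$ norm. Integrating the variable of a passive singleton produces the real kernel $\Pi$. We may thus regard $Y$ as a polynomial in $\Pi$ and in the functions $g^\#_x$ of the active blocks, and we differentiate it in that form.

Let $Y_j$ be the supremum of $Y$ over diagrams with at most $j$ active blocks, over their fixed points, and over conjugations. Then $Y_j\le\mathcal D^2$ and $Y_p=\mathcal D^2$. Set $Y_{-1}=0$.

Consider a diagram with $j$ active blocks, which contain $\alpha$ slots in total. We claim that
$$dY=(-\alpha Y+\mathcal A)\,ds+d\mathcal N,\qquad |\mathcal A|+\Big(\frac{d\langle\mathcal N\rangle}{ds}\Big)^{1/2}\prec\mathcal D^{3/2}Y_{j-1}^{1/4}+k_t^{-1/4}\mathcal D^2+\bar k^{-1},\tag{4.5}$$
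where $\mathcal N$ is a martingale.

Every term of Itô's formula in which some $\Pi$ is differentiated carries a factor $k_t^{-1/2}$. By (4.3) and (4.4), the rest of such a term is an integral of a product of two values $\Phi(g^\#,\dots,g^\#)$ against a weight of $L^1$ norm $\prec1$. So its drift, or its diffusion coefficient, is $\prec k_t^{-1/2}\mathcal D^2$.

In the other terms, $\Pi$ is frozen. They add up to $2\operatorname{Re}\langle h,dh\rangle$ plus the quadratic variation of $h$, with only the active slots differentiated. The first term of (4.3) gives $-\alpha Y$. There remain four kinds of contributions.

**(a)** *The drift $\tilde\delta$ in one active slot.* That slot now contains $g_w$ and becomes a passive singleton. So does its partner, if it has one. The new diagram has $j-1$ active blocks; call its function $h'$. The contribution to the drift of $h$ is $\int h'\,g_x(w)\tilde\delta(w)\,dw$. By Cauchy–Schwarz, its norm is $\prec Y_{j-1}^{1/2}$.

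**(b)** *The martingale part of one active slot.* Its quadratic variation grows at rate
$$\int|h'|^2\,|g_x(w)|^2\le\mathcal D\,\|h'\|_2\,\sup_x\|g_x\|_4^2\prec\mathcal D\,Y_{j-1}^{1/2}.$$
This bounds the quadratic variation of $h$. The corresponding martingale part of $Y$ has rate $\prec\mathcal D^3Y_{j-1}^{1/2}$.

**(c)** *The bracket of two slots in different active blocks.* These slots form a new active pair with variable $w$. Their former partners, if any, become passive singletons. There are again $j-1$ active blocks. The weight $g^\#_x(w)g^\#_{x'}(w)$ is $\prec1$ in $L^2(dw)$, so the contribution to the drift of $h$ has norm $\prec Y_{j-1}^{1/2}$.

**(d)** *The bracket of the two slots of an active pair.* It applies $T/\omega$, $U/\omega$ or $\bar U/\omega$ to $h$ in the variable of that pair. We have $T/\omega=J+\tau/\omega$, and applying $J$ makes the pair passive. By (4.2), the contribution has norm $\prec Y_{j-1}^{1/2}+k_t^{-1/4}\mathcal D$.

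Since $\|h\|_2\le\mathcal D$, this proves (4.5).

**Step 3. Diagrams with no active block are small at $s=0$.** Suppose there is a passive singleton. With the other slots filled, (4.1) and (4.2) show that $\Phi$ is a linear form of norm $\prec1$ on $L^2$ in that slot. As $\|\mathsf G/\sqrt\omega\|\lesssim\bar k^{-1/2}$, we get $Y\prec\bar k^{-1}$.

Otherwise the diagram is a pairing $\pi$. By Theorem 8 and Lemma 7, the first part of $\Phi$ contributes
$$\Big(\int\vartheta\Big)\prod_{\{i,j\}\in\pi}\operatorname{sinc}|y_i-y_j|,$$
up to an error $\prec\bar k^{-1/2}$. This is cancelled by the term $\pi$ of the second part, because $\operatorname{tr}\Pi-1\prec\bar k^{-1/2}$. Each other pairing gives a product of traces $\operatorname{tr}\Pi^r$ with at least one $r\ge2$. Such a product is $O(\bar k^{-1})$, since $0\le\Pi\lesssim\bar k^{-1}$. Thus $Y_0\prec\bar k^{-1}$ at $s=0$.

**Step 4. Iteration.** Assume that $\mathcal D_s\prec\Theta\,e^{-s/16}$ uniformly in $s$, for a deterministic $\Theta\ge1$. This is true for $\Theta=\bar k^{1/16}$. Put $\varrho=\Theta^{-2}+k^{-1/4}$.

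Integrating (4.5) with $j=\alpha=0$, and using Step 3, gives
$$Y_0\prec\varrho\,\Theta^2e^{-s/8}.$$
We used here that $k_t^{-1/4}e^{-s/8}$ increases with $s$, and that $\bar k^{-1}\le e^{-s/8}$.

For $j\ge1$ we have $\alpha\ge1$, so the initial value of $Y$, which is $\prec1$, is damped at least like $e^{-s}$. Induction on $j$ in (4.5) gives
$$Y_j\prec\varrho^{4^{-j}}\,\Theta^2e^{-s/8}.$$
For $j=p$, this says that $\Theta^2$ may be replaced by $\varrho^{4^{-p}}\Theta^2$. As long as $\Theta\ge N^\epsilon$, this gains a fixed power of $N$. Finitely many iterations give $\Theta\le N^\epsilon$, and $\epsilon$ is arbitrary. ▷

## 5 – Eigenfunctions and eigenvalues of $H$

### 5.1 Eigenfunctions

Here $V_0=0$ and $t_*=\sigma^2$. By the Borel–Cantelli lemma, the preceding estimates hold almost surely for all large $N$, with $E$ in a polynomially fine grid.

**Proof of Theorem 1 –** By (1.1) and the min-max principle, the eigenvalues of $H$ and $H_{\varepsilon(N)}$ below $4N^2$ differ by $O(N^{-90})$. The eigenvalue count follows from Corollary 9, as the shift $c'=O(\Lambda)$ does not affect it.

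Let $\phi=\phi_n$, with $N^2\le E_n<(N+1)^2$. Let $f$ be the projection of $\phi$ on the spectral subspace of $H_{\varepsilon(N)}$ for $[E_n-N^{-2},E_n+N^{-2}]$. By (1.1), $\|\phi-f\|_2\lesssim N^{-90}$. Hence
$$\|P\phi-Pf\|_\infty\le N^{-80}.\tag{5.1}$$

It remains to control the high frequencies of $\phi$. For $N'=2^jN$, let $\Delta_{N'}$ be smooth Littlewood–Paley blocks supported in $2N'\le|q|\le8N'$, whose sum over $j\ge0$ is 1 on $|q|\ge4N$. Write $\phi=(E_n+N'^2)(H+N'^2)^{-1}\phi$, and use (1.1) and Proposition 5(i) with $N'$ in place of $N$. This gives
$$\Big\|\Big(1-\frac{E_n+N'^2}{N'^2-\Delta}\Big)\Delta_{N'}\phi\Big\|_\infty\lesssim N'^{-1/3}\|\phi\|_\infty .$$
On the support of the block, the inverse of this multiplier has a kernel bounded in $L^1$. Summing over $j$, we get
$$\|\phi-P\phi\|_\infty\le N^{-1/4}\|\phi\|_\infty .\tag{5.2}$$
Since $\phi$ is bounded, (3.10), (5.1) and (5.2) give $\|\phi\|_\infty=O(N^\epsilon)$. ▷

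**Proof of Theorem 2 –** Fix $p$, $\vartheta$ and the $y_i$. Apply Theorem 10 with $\gamma$ small, with all $f_i$ equal to the above $f$, and with $E$ the grid point closest to $E_n-c'$. By (5.1) and (5.2), $\Phi(\phi,\dots,\phi)\to0$.

By Wick's formula for $\Psi$, this is (1.2) with $\sqrt E$ in place of $\sqrt{E_n}$. That difference moves the points by $O(N^{a-2})$. It is harmless, by (5.2) and Bernstein's inequality for $P\phi$.

So (1.2) holds almost surely for all $p$ and a countable dense set of $\vartheta$ and $y_i$. In particular $\sup_n\|\phi_n\|_p<\infty$ for each $p<\infty$, and $\|\nabla P\phi\|_p\lesssim N$. These bounds and (5.2) extend (1.2) to all $\vartheta$ and $y_i$, and also to indicator functions $\vartheta$ of open sets. With $p=4$ and Morrey's inequality, they give tightness for the topology of locally uniform convergence. Gaussian laws are determined by their moments, so the convergence in law follows. ▷

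**Proof of Corollary 3 –** Write $\mathsf a(x,\zeta)=\int\check{\mathsf a}(x,y)\,e^{iy\cdot\zeta}\,dy$. Then
$$\langle\phi_n,\mathrm{Op}_n(\mathsf a)\phi_n\rangle=\iint\check{\mathsf a}(x,y)\,\phi_n(x)\,\phi_n\big(x+y/\sqrt{E_n}\big)\,dx\,dy .$$
Apply (1.2) and dominated convergence, and note that $\operatorname{sinc}|y|$ is the average of $e^{iy\cdot\zeta}$ over $\zeta\in S^2$. ▷

### 5.2 Eigenvalues

A GOE matrix has off-diagonal entries of variance 1 and diagonal entries of variance 2. We use the following special case of the fixed energy universality theorem of Landon, Sosoe and Yau [LSY, Theorem 2.2].

**Theorem (Landon–Sosoe–Yau).** *Fix $\epsilon>0$. Let $D_n$ be deterministic diagonal $n\times n$ matrices of bounded norm. Assume that every interval of length $l\ge n^{\epsilon-1}$ in $[-1/2,1/2]$ contains $(1+o(1))\,ln/2$ of their eigenvalues, uniformly. Let $n^{2\epsilon-1}\le t\le n^{-1/2}$, and let $\mathsf W$ be a GOE matrix. Then the eigenvalues of $D_n+\sqrt{t/n}\,\mathsf W$, multiplied by $n/2$, converge in law to $\mathrm{Sine}_1$.*

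In the terminology of [LSY], the matrix $D_n$ is $(n^{\epsilon-1},n^{-1/10})$-regular, and the density of the free convolution at 0 is $1/2+o(1)$.

**5.2.1 The hidden GOE.** Let $N^2\le E<(N+1)^2$. For a small $\gamma>0$, set
$$\ell=N^\gamma,\qquad k=\ell^{200},\qquad L=\ell^5N,\qquad t_*=\sigma^2-\ell N^{-2}.$$
Write $b_{\sigma^2}-b_{t_*}=N^{-1}\sqrt\ell\,\xi'$, where $\xi'$ is a white noise. Take
$$V_0=N^{-1}\sqrt\ell\,(Q-Q_L)\xi',\qquad Z=\sqrt\ell\,Q_L\xi' .$$
Then $\|V_0\|_\infty\prec N^{2/3}$, the potential $Z$ is independent of $K_{t_*}$, and
$$H_\varepsilon=K_{t_*}+c'+N^{-1}Z .$$

We condition on $K_{t_*}$, and assume that it satisfies the estimates of Sections 3 and 4. Let $(\psi_i)$ be real orthonormal eigenfunctions of $K_{t_*}+c'$. Apply Theorem 10 with $p=4$, $\vartheta=1$ and $y_i=0$, in a window of half-width $k^3/N$ around $E$. Together with Corollary 9, it gives for $\gamma$ small enough
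$$\int Q_L(\psi_i\psi_j)\,Q_L(\psi_{i'}\psi_{j'})=\delta_{ij}\delta_{i'j'}+\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'}+O(k^{-100})\tag{5.3}$$
for all eigenfunctions in that window.

The main term is the covariance of $\mathsf W+\mathsf g\,\mathrm{Id}$, where $\mathsf W$ is a GOE matrix and $\mathsf g$ is an independent standard Gaussian variable. This covariance is uniformly non-degenerate on symmetric matrices, and the window contains $O(k^3)$ eigenvalues. Comparing the square roots of the two covariances, we obtain a coupling for which
$$\langle\psi_i,Z\psi_j\rangle-\sqrt\ell\,(\mathsf W_{ij}+\mathsf g\,\delta_{ij})\prec k^{-50}.\tag{5.4}$$

**5.2.2 Removing the other eigenfunctions.** Let $E'$ be one of the $k$ energies $E+3kj/N$, with $0\le j<k$. Let $d_i$ be the eigenvalues of
$$K=N(K_{t_*}+c'-E'),$$
and set $I=\{i:|d_i|\le k\}$. Note that $N(H_\varepsilon-E')=K+Z$.

**Proposition 11.** *There are an integer $n_0$ and a real number $\mathsf s=O(\ell^{17})$, both determined by $K$, with the following property. Define the $I\times I$ matrix*
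$$A=D+\sqrt\ell\,\mathsf W_I,\qquad D=\operatorname{diag}(d_i)_{i\in I}-\mathsf s+\sqrt\ell\,\mathsf g .$$
*For any given bounded $\lambda\in\mathbb R$, with high probability, either $\operatorname{dist}(\lambda,\operatorname{spec}A)<\ell^{-1/2}$, or*
$$\#\{\text{eigenvalues of }K+Z\text{ below }\lambda\}=n_0+\#\{\text{eigenvalues of }A\text{ below }\lambda\}.$$

**Proof –** Let $R=\sum_{i\notin I}(d_i-\lambda)^{-1}\psi_i\otimes\psi_i$. By Corollary 9, for $|d_i|\le N^3/2$ the eigenfunctions are $\prec1$, and a unit interval contains $\prec1$ of the $d_i$. On this part of the spectrum we use the bound $\|\mathcal S_L[X]\|\le\sup_xX(x,x)$, valid for $X\ge0$. On the rest we use $\|\mathcal S_L[X]\|\lesssim L^3\|X\|$ and the Hilbert–Schmidt bound of Proposition 5(i). We get
$$\big\|\mathcal S_L[\,|R|\,]\big\|\prec\ell^{15},\qquad \operatorname{tr}R^2\prec k^{-1}.\tag{5.5}$$

**Step 1. Schur complement.** Set $X=|R|^{1/2}Z|R|^{1/2}$. By Wick's formula and (5.5),
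$$\mathbb E\operatorname{tr}X^4\le3\operatorname{tr}(\mathbb EX^2)^2\prec\ell^{32}/k .$$
Hypercontractivity gives $\|X\|\prec\ell^{-42}$. Likewise $\||R|^{1/2}Z\psi_i\|_2^2\prec\ell^{16}$ for $i\in I$.

The compression of $K+Z-\lambda$ to the span of the $\psi_i$, $i\notin I$, is $|R|^{-1/2}(\operatorname{sgn}R+X)|R|^{-1/2}$. It is therefore invertible, with $n_0=\#\{i:d_i<-k\}$ negative eigenvalues. So the number of negative eigenvalues of $K+Z-\lambda$ is $n_0$ plus that of the Schur complement. The entries of the latter are
$$(d_i-\lambda)\delta_{ij}+\langle\psi_i,Z\psi_j\rangle-\langle Z\psi_i,RZ\psi_j\rangle+O(\ell^{-20}),\qquad i,j\in I .$$
The third term is quadratic in $\xi'$. It differs from its mean $\ell\langle\psi_i,\mathcal S_L[R]\psi_j\rangle$ by
$$\prec\ell\,\|\psi_i\|_\infty\|\psi_j\|_\infty\|R\|_{HS}\prec\ell k^{-1/2}.$$

**Step 2. The mean is almost scalar.** Write
$$R=\operatorname{Re}\,(K-\mathrm i\sqrt k)^{-1}-\sum_{l\in I}\frac{d_l}{d_l^2+k}\,\psi_l\otimes\psi_l+R' .$$
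The eigenvalues of $R'$ vanish on $I$ and are $O(\sqrt k/d_l^2)$ elsewhere. As in (5.5), this gives $\|\mathcal S_L[R']\|\prec k^{-1/2}$.

By (5.3), the second term contributes to $\langle\psi_i,\mathcal S_L[R]\psi_j\rangle$ a fixed multiple of $\delta_{ij}$, up to $O(k^{-1/2})$.

For the first term, use Lemma 6 and Theorem 8 with $N\eta=\sqrt k$. Its contribution is a fixed multiple of $\delta_{ij}$, up to an error $\prec N/L+k^{-1/4}\lesssim\ell^{-5}$.

Thus $\ell\langle\psi_i,\mathcal S_L[R]\psi_j\rangle-\mathsf s\,\delta_{ij}\prec\ell^{-4}$, where $\mathsf s$ does not depend on $\lambda$. By (5.5), $\mathsf s=O(\ell^{17})$. Together with (5.4), this shows that the Schur complement is $A-\lambda+\mathcal E$, where all entries of $\mathcal E$ are $\prec\ell^{-4}$.

**Step 3. The error $\mathcal E$ does not change the count.** Let $\Omega=(|D|+\ell^3)^{-1/2}$. Then $\operatorname{tr}\Omega^2\prec1$ and $\operatorname{tr}\Omega^4\prec\ell^{-3}$. Hence
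$$\|\Omega\mathcal E\Omega\|\le\|\Omega\mathcal E\Omega\|_{HS}\prec\ell^{-4},\qquad \|\Omega\sqrt\ell\,\mathsf W_I\Omega\|^4\prec\ell^{-1},$$
the second bound being obtained as in Step 1.

Put $\zeta=\mathrm i\ell^3$ and $G_A=(A-\zeta)^{-1}$. The second bound and a Neumann series give $\|\Omega^{-1}G_A\Omega^{-1}\|\lesssim1$. The Ward identity then gives $\|G_A\Omega^{-1}\|^2\lesssim\ell^{-3}$. Now
$$(A-\lambda)^{-1}=G_A+(\lambda-\zeta)G_A^2+(\lambda-\zeta)^2G_A(A-\lambda)^{-1}G_A .$$
If $\operatorname{dist}(\lambda,\operatorname{spec}A)\ge\ell^{-1/2}$, it follows that $\|\Omega^{-1}(A-\lambda)^{-1}\Omega^{-1}\|\lesssim\ell^{7/2}$. So $A-\lambda+r\mathcal E$ is invertible for all $r\in[0,1]$, and its number of negative eigenvalues does not depend on $r$. ▷

**Proof of Theorem 4 –** Condition also on $\mathsf g$, which is $\prec1$. By Corollary 9, the $d_i$ have density $(1+o(1))/4\pi^2$ on all scales larger than $\ell^{1/8}$. So the theorem of Landon, Sosoe and Yau applies to $A/k$, with
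$$n=|I|\sim k/2\pi^2,\qquad t=\ell n/k^2,\qquad \epsilon=1/800 .$$
The eigenvalues of $A/4\pi^2$ thus converge in law to $\mathrm{Sine}_1$. This holds along every sequence of admissible conditioning data, hence uniformly in these data.

Let $\varphi$ be a bounded function of the numbers of points in finitely many bounded intervals. Recall that the eigenvalues of $H$ and $H_\varepsilon$ differ by $O(N^{-90})$. Apply Proposition 11 at points just to the left and right of each rescaled endpoint. With high probability,
$$\varphi(\Xi_{E'})=\varphi\big(\operatorname{spec}A/4\pi^2\big),$$
unless $A/4\pi^2$ has an eigenvalue within $\ell^{-1/2}$ of an endpoint. The probability of that exception tends to 0, since $\mathrm{Sine}_1$ has no fixed atoms. Taking $E'=E$ proves the first statement.

For the second statement, note that the $k$ energies $E'=E+3kj/N$ have disjoint index sets $I$. The corresponding blocks $\mathsf W_I$ are independent. So are the matrices $A$, and the exceptional events, given the conditioning. By Hoeffding's inequality, for every $\epsilon>0$,
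$$\Big|\frac1k\sum_{j=0}^{k-1}\varphi\big(\Xi_{E+3kj/N}\big)-\mathbb E\,\varphi(\mathrm{Sine}_1)\Big|\le\epsilon\tag{5.6}$$
outside an event of probability $O(N^{-10})$, once $N$ exceeds the almost surely finite threshold coming from (1.1).

By Fubini's theorem, almost surely the set of energies $E$ for which (5.6) fails has finite Lebesgue measure. Averaging (5.6) in $E$ gives
$$\frac1{\bar E}\int_0^{\bar E}\varphi(\Xi_E)\,dE\longrightarrow\mathbb E\,\varphi(\mathrm{Sine}_1)\qquad\text{almost surely}.$$
Countably many functions $\varphi$ determine convergence in law, which concludes the proof. ▷

## A – The free resolvent

**Proof of Lemma 7 –** Let $\operatorname{Re}z\in[N^2/5,3N^2]$ and $\operatorname{Im}z\asymp N$, so that $\operatorname{Im}\sqrt z\asymp1$. By the method of images, uniformly on the fundamental cell,
$$R_z(x)=\sum_{n\in\mathbb Z^3}\frac{e^{i\sqrt z|x+n|}}{4\pi|x+n|}=\frac{e^{i\sqrt z|x|}}{4\pi|x|}+O(1).\tag{A.1}$$
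In Fourier variables, the kernel of $P^\perp R_z$ has $L^2$ norm $O(N^{-1/2})$, and its imaginary part is uniformly $O(1)$. The same holds with $1-Q$ in place of $P^\perp$.

A shell of unit width and radius $r\ge1$ contains $O(r^2)$ frequencies. This gives $\|M\|_\infty\lesssim N\log N$ and $|m|\lesssim\Lambda$. The formulas for $\operatorname{Im}m$ and $\operatorname{Im}M$ follow from (A.1), since $\sqrt{z_0}=\sqrt E+O(N^a)$.

For $z=E+iN$, (A.1) also gives $(R_{z_0}-R_z)(0)=O(N^a)$. Any partial sum of $(|q|^2-z)^{-1}$ over frequencies $|q|_\infty>4N$ changes by $O(\Lambda/N)$ when $z$ moves by $O(\Lambda)$. These two facts give the formula for $M(0)+\Sigma_\Lambda(z_t)$, which completes (i).

The projection $P$ is bounded on $L^{5/2}$, so $\|M\|_{5/2}\lesssim1$ by (A.1). Hence $\|M\|_4^4\lesssim\|M\|_\infty^{3/2}$. The Ward identity gives $\|M\|_2^2=\operatorname{Im}M(0)/\eta_0$. This proves (ii).

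For (iii), we may replace $M$ by $R=R_{z_0}$, with an error $o(1)$. On a small fixed ball $B_r$ around 0, we have $|R|^2\ge1$. The Fourier coefficients of $\mathbf 1_{B_r}$ at non-zero frequencies have modulus at most $(1-c)|B_r|$, for some $c>0$. Splitting $|R|^2$ into the non-negative functions $|R|^2-\mathbf 1_{B_r}$ and $\mathbf 1_{B_r}$ gives the claim for $|M|^2$.

Next, by (A.1),
$$\int_{B_r}R^2e_q=\frac1{4\pi}\int_0^re^{2is\operatorname{Re}\sqrt{z_0}}\operatorname{sinc}(|q|s)\,ds+O(r^2).$$
The last integral is $o(1)$ uniformly in $q$: take absolute values if $|q|\ge\sqrt N$, and integrate by parts otherwise. On the other hand, $\int_{B_r}|R|^2=r/4\pi+O(r^2)$. So
$$\Big|\int R^2e_q\Big|\le\int|R|^2-\frac r{4\pi}+O(r^2)+o(1),$$
and it remains to choose $r$ small. ▷

## B – High frequencies

We use the exponential change of unknown of Hairer and Labbé [HL1], with a second order term as in [GUZ].

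**Proof of Proposition 5 –**

**Step 1. Stochastic estimates.** Set
$$W_1=\Delta^{-1}V,\qquad S_2=|\nabla W_1|^2-c_V,\qquad W_2=(N^2-\Delta)^{-1}S_2,\qquad S_3=\nabla W_1\cdot\nabla W_2,$$
and $W=W_1+W_2$. These are stationary trigonometric polynomials of polynomial degree, in Wiener chaoses of order at most 3. By hypercontractivity, their uniform norms are $\prec$ their pointwise standard deviations. The same holds for their derivatives and Littlewood–Paley blocks.

Wick's formula gives
$$\mathbb E|\hat S_2(q)|^2\lesssim\sum_{|l|,|q-l|\ge\Lambda}|l|^{-2}|q-l|^{-2}\lesssim(\Lambda+|q|)^{-1},$$
so that $\mathbb E|\widehat{\nabla W_2}(q)|^2\lesssim(N+|q|)^{-3}$. Separating the third and first chaoses of $S_3$, we get
$$\mathbb E|\hat S_3(q)|^2\lesssim\sum_l\frac1{|l|^2(N+|q-l|)^3}+\frac1{1+|q|^2}\Big(\sum_l\frac1{|l|^2(N+|q-l|)}\Big)^2\lesssim\frac{\log^2N}{1+|q|^2},$$
the sums being over $\Lambda\le|l|\lesssim N^{A_0}$. Therefore
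$$\|W_1\|_\infty\prec\Lambda^{-1/2},\qquad \|W_2\|_\infty\prec(N\Lambda)^{-1/2},\qquad \|\nabla W_2\|_\infty+\|W\|_{C^{1/2}}+\|S_3\|_{C^{-1/2}}\prec1 .$$

The frequencies of $W$ are $O(N^{A_0})$, so $\|e^{2W}\|_{C^{1/2+\epsilon}}\prec N^{A_0\epsilon}$ for every small $\epsilon>0$. The product estimate in Hölder spaces then gives $\|e^{2W}S_3\|_{C^{-1/2}}\prec1$. Hence
$$e^{2W}S_3=(N^2-\Delta)h,\qquad N\|h\|_\infty+\|\nabla h\|_\infty\prec N^{-1/2}.\tag{B.1}$$

**Step 2. The resolvent at $-N^2$.** Put $\mathcal L=N^2-\Delta$. A direct computation gives
$$e^W(K_0+N^2)e^W=-\nabla\cdot e^{2W}\nabla+e^{2W}\big(N^2-N^2W_2-2S_3-|\nabla W_2|^2+V_0\big)=\mathcal L+\mathcal K_1+\mathcal K_2,$$
where $\mathcal K_1=-2\nabla\cdot W_1\nabla+2N^2W_1$, and $\mathcal K_2$ is the rest.

The operators $\nabla\mathcal L^{-1/2}$ and $N\mathcal L^{-1/2}$ are bounded on $L^p$, for $1<p<\infty$. For the term (B.1), use the identity $(\Delta h)f=\nabla\cdot(f\nabla h)-\nabla h\cdot\nabla f$. Step 1 gives
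$$\|\mathcal L^{-1/2}\mathcal K_1\mathcal L^{-1/2}\|_{L^p\to L^p}\prec\Lambda^{-1/2},\qquad \|\mathcal L^{-1/2}\mathcal K_2\mathcal L^{-1/2}\|_{L^p\to L^p}\prec(N\Lambda)^{-1/2}.$$

So $B=e^W(\mathcal L+\mathcal K_1+\mathcal K_2)^{-1}e^W$ is positive and given by a Neumann series, and $\|B\|_{HS}\lesssim\|\mathcal L^{-1}\|_{HS}\lesssim N^{-1/2}$. For $p>3$ we have $\|\mathcal L^{-1/2}\|_{L^p\to L^\infty}\lesssim N^{-1+3/p}$. Taking $p$ arbitrarily large, and using symmetry for the $L^1$ norm, we obtain at $t=0$
$$N^2\|B-\mathcal L^{-1}\|_*\prec\Lambda^{-1/2}.\tag{B.2}$$

The term of first order in $W_1$ in the expansion of $B$ is
$$W_1\mathcal L^{-1}+\mathcal L^{-1}W_1-\mathcal L^{-1}\mathcal K_1\mathcal L^{-1}.$$
It vanishes between two projections $P$, because the frequencies of $W_1$ exceed $\Lambda$. So, still at $t=0$,
$$N^2\|P(B-\mathcal L^{-1})P\|\prec(N\Lambda)^{-1/2}.\tag{B.3}$$

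Since $\sup_t\|Qb_t\|_\infty+|c'|\prec\Lambda^{3/2}$, another Neumann series extends (B.2) to $K_t$ and $K_t+c'$, with right hand side $\Lambda^{3/2}N^{-2}$. This proves (i).

**Step 3. Other values of $z$.** Denote by an index $\flat$ the objects at $z=-N^2$. By (2.1),
$$F_\flat=P^\perp BP(PBP)^{-1},\qquad G^\perp_\flat=B-BP(PBP)^{-1}PB .$$
With $\zeta=z+N^2$, the resolvent identity gives
$$G^\perp=G^\perp_\flat(1-\zeta G^\perp_\flat)^{-1},\qquad F=(1+\zeta G^\perp)F_\flat,\qquad \mathsf G^{-1}=(PBP)^{-1}-\zeta\big(P+F_\flat^{\mathsf t}F\big).$$

For $|z|\le4N^2$, the operators $N^{-2}P\mathcal L$ and $N^2P^\perp R_z$ have norm $\|\cdot\|_*\lesssim\log^3N$. Indeed, each is the product of $P$ or $P^\perp$ with a smooth Fourier multiplier whose kernel is bounded in $L^1$. The inverses in the formulas for $F$ and $G^\perp$ are therefore given by Neumann series around their values for the Laplacian. This shows that
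$$\|F\|_*+N^2\|G^\perp-P^\perp R_z\|_*\prec N^2\|B-\mathcal L^{-1}\|_* ,$$
which proves (ii).

At $t=0$, (B.2) now gives $\|F\|+\|F_\flat\|\prec\Lambda^{-1/2}$. With (B.3), we conclude that
$$\|\mathsf G^{-1}-P(-\Delta-z)\|\prec N^2(N\Lambda)^{-1/2}+N^2\Lambda^{-1}\lesssim N^{1-a/2},$$
which proves (iii). ▷
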